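\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sE}{\mathsf{E}_X}
\newcommand{\sP}{\mathsf{P}_X}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Sine}{\mathrm{Sine}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
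\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Wigner--Dyson Statistics from Point Scatterers]{Wigner--Dyson Statistics for a Fixed Hamiltonian\\ from Point Scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Laplacian on a flat three-dimensional torus with a magnetic flux and $K$ point scatterers. Its geometry is specified by $3K+9$ real parameters. We prove that, for almost all values of these parameters and all coupling constants, the local eigenvalue statistics in the high-energy limit lie within $\eps_K$ of the sine process, where $\eps_K\to0$ as $K\to\infty$. With infinitely many scatterers of rapidly decreasing scattering length, we obtain a single operator whose level spacing distribution is exactly that of the GUE. The statistics are collected along the spectrum of one operator, without any ensemble average. The proof combines bounds for Diophantine equations among the lattice points of a thin shell with a universality theorem for sums of rank-one matrices which needs only four moments. The missing moments are recovered by comparing two independent copies of the eigenvector dynamics.
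\end{abstract}

\maketitle

\section{Introduction}

Wigner brought random matrices into physics in order to describe the energy levels of one given Hamiltonian \cite{Wigner}. He proposed that the level spacings, collected along the spectrum, are distributed like those of a large Gaussian matrix. For matrices with independent entries, the universality of these spacings is now a theorem \cite{EY,TV}. Much less is known about a given Hamiltonian. In particular, the conjecture of Bohigas, Giannoni and Schmit \cite{BGS} on classically chaotic systems remains open.

One way to approach the problem is to reduce the number of random variables. Adhikari, Lemm and Yau \cite{ALY} proved the global Marchenko--Pastur law for $N\times N$ matrices generated by the skew-shift from $O(N)$ random variables. Adhikari and Lemm \cite{AL} proved a local law for rows of random polynomial phases by counting solutions of Diophantine equations. They framed this as part of a program to derive random matrix statistics from less and less randomness. Since then, optimal local laws have been obtained for independent rows with concentrated quadratic forms \cite{FMPW,MM}, and bulk universality has been proved for random regular graphs of fixed degree \cite{HHW,OAI}. In all these models the amount of randomness grows with the number of eigenvalues. For a fixed operator on a flat torus, the known results concern the Poissonian pair correlation of the free Laplacian \cite{Sarnak,EMM,Marklof}.

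The simplest operators expected to cross over from Poisson to random matrix statistics are obtained by adding point scatterers to an integrable billiard. They were proposed by \v{S}eba \cite{Seba} as a model of wave chaos; see \cite{SC} for three dimensions. One scatterer gives statistics of an intermediate type, which can be computed if the free spectrum is assumed to be Poissonian \cite{BGeS}. Rigorous results on the spacings for one scatterer are in \cite{RU}. Numerical and semiclassical studies \cite{LMW} indicate that random matrix behavior improves as scatterers are added.

In this paper we prove that the crossover takes place on the three-torus with a generic flux. For any prescribed accuracy, a \emph{fixed} number of scatterers produces GUE statistics throughout the high-energy limit (Theorem \ref{thm:main}). Infinitely many scatterers produce them exactly (Theorem \ref{thm:single}). Both statements hold for almost every choice of the torus, the flux and the positions. Inverse spectral theory can of course manufacture operators with a prescribed spectrum. Apart from such constructions, we know of no earlier proof of Wigner--Dyson spacings for a fixed Schr\"odinger operator on a compact manifold.

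The model is a close relative of the one in \cite{AL}. There a row is a character of $\Z^d$ restricted to the moment curve. Here each scatterer contributes a character of $\Z^3$ restricted to a thin ellipsoidal shell. In both cases moments of the rows count solutions of Diophantine equations, and only equations in few variables can be controlled. We stress that our result does not settle a case of the conjecture of \cite{BGS}: the classical motion is free, and the mechanism is diffraction.

\section{Model and main results}

\subsection{The model}
Let $e(t)=e^{2\pi\ii t}$ and $\T^3=\R^3/\Z^3$. Let $Q$ be a positive definite real $3\times3$ matrix and let $\alpha\in\R^3$. The free Hamiltonian $\cH_0$ on $L^2(\T^3)$ multiplies $e(\xi\cdot x)$, $\xi\in\Z^3$, by
\[
q(\xi)=(\xi+\alpha)\cdot Q(\xi+\alpha).
\]
It is the Laplacian of a flat metric with Aharonov--Bohm flux, or Bloch momentum, $\alpha$. Weyl's law says that $\#\{q\le E\}\sim\int_0^E\rho$, where $\rho(E)=2\pi\sqrt{E/\det Q}$. With $|x|_Q^2=x\cdot Q^{-1}x$ and $\Im\sqrt z>0$, the Green's function is
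\begin{equation}\label{eq:images}
g_z(x)=\frac{\pi}{\sqrt{\det Q}}\sum_{\gamma\in\Z^3}e(-\alpha\cdot(x+\gamma))\frac{e(\sqrt z\,|x+\gamma|_Q)}{|x+\gamma|_Q}.
\end{equation}
We define $g_z(0)$ by replacing the term $\gamma=0$ with $\ii\pi\rho(z)$. For all $x$, including $x=0$,
\begin{equation}\label{eq:gdiff}
g_z(x)-g_w(x)=\sum_{\xi\in\Z^3} e(\xi\cdot x)\Big(\frac1{q(\xi)-z}-\frac1{q(\xi)-w}\Big).
\end{equation}

\begin{defn}[The Hamiltonian]
Let $x_1,\dots,x_K\in\T^3$ be distinct and let $\tau_1,\dots,\tau_K\in\R$. Put $\Gamma_{jl}(z)=g_z(x_j-x_l)-\tau_j\delta_{jl}$. The self-adjoint operator $\cH_K$ is defined by
\begin{equation}\label{eq:krein}
(\cH_K-z)^{-1}=(\cH_0-z)^{-1}-\sum_{j,l=1}^K[\Gamma(z)^{-1}]_{jl}\,\big|g_z(\cdot-x_j)\big\rangle\big\langle g_{\bar z}(\cdot-x_l)\big|.
\end{equation}
\end{defn}

This is the standard Hamiltonian with point scatterers at the $x_j$ \cite{AGHH,CdV}. The scattering lengths are proportional to $1/\tau_j$. The spectrum $\lambda_1\le\lambda_2\le\dots$ is discrete, and its counting function differs from that of $\cH_0$ by at most $K$. Taking the trace in \eqref{eq:krein} gives
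\begin{equation}\label{eq:trace}
\sum_j\Im\frac1{\lambda_j-z}=\Im\big(g_z(0)-\tr\Gamma(z)^{-1}\Gamma'(z)\big).
\end{equation}

\subsection{Main results}
Let $\sP$ be the probability measure on $[X,2X]$ with density proportional to $\rho$, and let $\sE$ be its expectation. For an operator $\cH$ with eigenvalues $\lambda_j$, let $\mathcal L_X(\cH)$ be the law of the configuration
\begin{equation}\label{eq:config}
\{\pi\rho(E)(\lambda_j-E)\}_{j\ge1},\qquad E\sim\sP.
\end{equation}
The operator is fixed here, and only the point of observation $E$ varies. Let $\Sine$ be the law of the determinantal process with kernel $\sin(x-y)/\pi(x-y)$, which is the bulk limit of the GUE. We fix a metric for the vague topology on configurations. We write $\dist$ for the associated bounded Lipschitz distance between laws, which is convex and metrizes weak convergence.

\begin{thm}[Main result]\label{thm:main}
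There are positive numbers $\eps_K\to0$ with the following property. For almost every $(Q,\alpha)$, every $K$, almost every $(x_1,\dots,x_K)$, and all $\tau_1,\dots,\tau_{K-1}\in\R$,
\[
\limsup_{X\to\infty}\ \sup_{\tau_K\in\R}\ \dist\big(\mathcal L_X(\cH_K),\Sine\big)\le\eps_K.
\]
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item If the geometry is drawn at random, the model contains $3K+9$ random variables, however many eigenvalues are observed.
\item One should not expect $\eps_K=0$. The counting function stays within $K$ of the free one, whose number variance is Poissonian. Our proof gives no rate for $\eps_K$.
\item The uniformity in $\tau_K$ is what allows us to add scatterers one at a time in Theorem \ref{thm:single}.
\end{enumerate}
\end{rmk}

\subsection{Level spacings}
Let $s_j=\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)$, with $\rho=0$ on the negative axis. Let $F_{\mathrm{GUE}}$ be the distribution function of the Gaudin--Mehta law, that is, of the spacings of the sine process normalized to mean one. Set
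\[
\mathcal D_N(\cH)=\sup_{s\ge0}\Big|\frac1N\#\{j\le N:s_j\le s\}-F_{\mathrm{GUE}}(s)\Big|.
\]

\begin{cor}[Level spacings]\label{cor:gaps}
There are numbers $\eps_K'\to0$ such that $\limsup_{N}\mathcal D_N(\cH_K)\le\eps'_K$ for all parameters as in Theorem \ref{thm:main}.
\end{cor}

\subsection{A Hamiltonian with exact GUE statistics}

\begin{thm}[Infinitely many scatterers]\label{thm:single}
For almost every $(Q,\alpha)$ and almost every sequence $x_1,x_2,\ldots\in\T^3$, the following holds whenever each $\tau_K$ is sufficiently large in terms of its predecessors and of the geometry. The operators $\cH_K$ converge in the norm resolvent sense to a semibounded self-adjoint operator $\cH_\infty$ with discrete spectrum, and
\[
\lim_{X\to\infty}\mathcal L_X(\cH_\infty)=\Sine,\qquad\lim_{N\to\infty}\mathcal D_N(\cH_\infty)=0.
\]
\end{thm}

Corollary \ref{cor:gaps} and Theorem \ref{thm:single} are deduced from Theorem \ref{thm:main} in the appendix.

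\subsection{Proof Strategy}
We reduce Theorem \ref{thm:main} to a statement about matrices. A random complex vector $y$ is called \emph{admissible} if, for $\chi=0$ or for $\chi=1$,
\begin{equation}\label{eq:adm}
\E\,\bar y_ay_b=\delta_{ab},\qquad \E\,\bar y_ay_b\bar y_cy_d=\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{bc}-\chi\one_{a=b=c=d}.
\end{equation}
These are the moments of independent standard complex Gaussians ($\chi=0$) and of independent uniform phases ($\chi=1$). Nothing is assumed about higher moments. Let $D_n=\{z:|z-\ii n|\le n/2\}$.

\begin{thm}[Universality for admissible vectors]\label{thm:matrix}
For each $K$, let $H_K$ be a deterministic Hermitian matrix of any size with
\begin{equation}\label{eq:base}
\sup_{z\in D_K}|1+\tr(H_K-z)^{-1}-\ii|\le K^{-1/3},
\end{equation}
and let $y_1,\dots,y_K$ be independent admissible vectors, whose laws may differ and may depend on $K$. Then the eigenvalue configuration of $H_K+\sum_{j\le K}y_jy_j^*$ converges in law to $\Sine$.
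\end{thm}

Since the data are arbitrary, the distance to $\Sine$ is at most some $\delta_K\to0$ which depends only on $K$. The proof of Theorem \ref{thm:main} has six steps.
\begin{enumerate}
\item Diophantine equations in thin shells
\item From fixed scatterers to independent admissible vectors
\item Reduction to a finite matrix
\item Local law and central limit theorem for the resolvent
\item High moments and Gaussian overlaps
\item Gaussian vectors and conclusion
\end{enumerate}

There are two main difficulties. First, the positions $x_j$ are fixed, so no independence is available at the outset. In Step 2 we show that $O(\log\log X)$ sample energies determine the statistics on $[X,2X]$. Conditioning on what happens at these energies costs only a power of $\log X$, while Step 1 gains a power of $X$.

Second, each vector $y_j$ moves the eigenvalues by an amount comparable to their spacing, so a comparison based on four moments has no small parameter. We must show that the overlap of $y_j$ with an eigenvector $u$ of the remaining matrix is Gaussian. In Step 5 we write its moments as the pairing of a tensor built from $y_j$ with a tensor built from $u$. By Step 4, the first tensor is close to its Gaussian counterpart in Hilbert--Schmidt norm. The norm of the second is a moment of the overlap of two independent copies of $u$, and delocalization makes it just small enough.

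\subsection{Discussion}
\subsubsection{Related methods}
Averaging over quadratic forms, as in Step 1, goes back to \cite{Sarnak,VanderKam}. The sampling in Step 2 is in the spirit of \cite{CS}. Step 4 is a discrete form of the method of characteristics \cite{HL,vSW}, and variance bounds for quadratic forms were used for the global law in \cite{BZ}. The use of independent copies in Step 5 is inspired by \cite{DF,CG}. Reaching the sine kernel through a small Gaussian component is the idea of \cite{Johansson}. Our version with few Gaussian vectors follows \cite{Metcalfe,GP}, and is closest to the use of Gaussian rows and columns in \cite{Himwich}.

\subsubsection{Future Directions}
For $\alpha=0$ one expects GOE statistics. This would require new arguments in Steps 1 and 6. It would also be interesting to replace ``almost every'' by explicit Diophantine conditions, as was done for the free pair correlation in \cite{EMM,Marklof}.

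\section{Step 1: Diophantine equations in thin shells}

We let $X$ run through the sequence $X_l=e^{\sqrt l}$, along which $(\log X)^{-3}$ is summable. Since $X_{l+1}/X_l\to1$, our limiting statements about $\sP$ then extend to all $X\to\infty$. For $\Lambda\in\mathbb N$ set
\[
a_\xi=\pi\rho(E)(q(\xi)-E),\qquad W(E)=\{\xi\in\Z^3:-e^\pi\Lambda\le a_\xi\le\Lambda\},
\]
\[
\cR(E)=\big\{\xi_1-\xi_2+\xi_3-\xi_4:\ \xi_j\in W(E),\ \{\xi_1,\xi_3\}\ne\{\xi_2,\xi_4\}\big\}.
\]
The asymmetry of the window will normalize the coupling in Step 3. A \emph{test function} is a bounded, compactly supported function $f(u,a)$ on $[1,2]\times\R$ which is continuous off finitely many lines $a=\mathrm{const}$. We write $f(a)=f(E/X,a)$ and $\|f\|=\sup_u\|f(u,\cdot)\|_{L^2(\R)}$.

\begin{prop}\label{prop:shell}
For almost every $(Q,\alpha)$, every $\Lambda$ and every test function $f$:
\begin{enumerate}[label=(\alph*)]
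\item there is $c>0$ such that $\sup_{\eta\in\Z^3}\sP(\eta\in\cR(E))\le X^{-c}$ for large $X$;
\item $\limsup_X\sE\big|\sum_\xi f(a_\xi)-\frac1\pi\int f(a)\,da\big|^2\le\|f\|^2$.
\end{enumerate}
\end{prop}

Put $k=\sqrt X$. For the proof, let $Q$ and $\alpha'$ be independent with smooth, compactly supported densities, which are positive on a prescribed compact set of positive matrices and on $[0,1]^3$, respectively. Let $\alpha=k\alpha'$. Both claims are $\Z^3$-periodic in $\alpha$, and the law of $(Q,\alpha\bmod\Z^3)$ dominates a fixed multiple of Lebesgue measure over the prescribed set. By Markov's inequality and Borel--Cantelli, it suffices to obtain errors $O(k^{-c})$ on average. In terms of $\theta=\xi/k$, which may be confined to a bounded set,
\[
\tilde q(\theta):=q(\xi)/X=\theta\cdot Q\theta+b\cdot\theta+\alpha'\cdot Q\alpha',\qquad b=2Q\alpha',
\]
and $(Q,b)\in\R^9$ has a smooth, compactly supported density.

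\begin{proof}[Proof of (a)]
Let $E,E'\sim\sP$ be independent and let $U=k^{-1}(W(E)\cup W(E'))$. The ten coefficients of the polynomial $\tilde q-E/X$, together with $(E'-E)/X$, have a bounded and compactly supported density. Given $(E'-E)/X$, the event $\theta\in U$ confines the value of this polynomial at $\theta$ to two intervals of length $O(k^{-3})$. Let $\Delta_r(\theta_1,\dots,\theta_r)$ be the Gram determinant of the evaluations at $\theta_1,\dots,\theta_r$, regarded as linear forms in the ten coefficients. It is a polynomial, and
\begin{equation}\label{eq:gram}
\PP(\theta_1,\dots,\theta_r\in U)\le Ck^{-3r}\Delta_r^{-1/2}.
\end{equation}

Call a polynomial $P$ in $r$ points \emph{avoided} if there is $c>0$ such that, for all $\eps\in[1/k,1]$, with probability $1-O(\eps^c)$ we have $|P|>\eps$ on all $r$-tuples of distinct points of $U$. If $P\not\equiv0$, the Remez inequality shows that $|P|\le\eps$ holds on $O(\eps^{c_1}k^{3r})$ lattice tuples, for some $c_1\in(0,1]$. Sum \eqref{eq:gram} over those among them with $\Delta_r>\eps^{c_1}$. This shows:
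\begin{equation}\label{eq:avoid}
\text{if $\Delta_r$ is avoided, so is every nonzero polynomial in $r$ points.}
\end{equation}

We now bootstrap. Suppose that each of $r\le2s+1$ points has distance at least $\delta$ from the affine hull of any $s$ of the others. For each point, a product of two affine functions with bounded coefficients vanishes at the others and has modulus at least $\delta^2$ at that point. Hence $\Delta_r\ge c\delta^{4r}$. Since $\Delta_2\ge c|\theta_1-\theta_2|^2$, summing \eqref{eq:gram} shows that $U$ contains two points within distance $\eps$ with probability $O(\eps^2)$. The case $s=1$ therefore shows that $\Delta_3$ is avoided. By \eqref{eq:avoid}, so is the squared area of a triangle, and the case $s=2$ gives $\Delta_4$ and $\Delta_5$. Then the volume of a tetrahedron is avoided, and the case $s=3$ gives $\Delta_6$ and $\Delta_7$. Thus every nonzero polynomial in at most seven points is avoided.

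The sets $W(E)$ and $W(E')$ are disjoint with probability $1-O(k^{-3})$. In that case a common element of $\cR(E)$ and $\cR(E')$ gives a nontrivial linear relation, with bounded coefficients, among at most eight distinct points of $U$. Relations among at most seven points have probability $O(k^{-c})$ by the above. The remaining relation is
\[
\theta_8=\theta_5-\theta_6+\theta_7-\theta_1+\theta_2-\theta_3+\theta_4.
\]
Substituting it in $\Delta_8$ gives a polynomial $P$ in seven points, and $P\not\equiv0$. To see this, use coordinates $(t_1,t_2,t_3)$. Take $\theta_1,\dots,\theta_4$ generic in $\{t_3=0\}$ and $\theta_5,\theta_6,\theta_7$ generic in $\{t_1=0\}$. Quadratic polynomials interpolate any values at the first four points. Multiples of $t_3$ then adjust the values at the next three, and $t_1t_3$ adjusts the value at $\theta_8$.

So $P$ is avoided. By \eqref{eq:gram}, solutions in $U$ with $|P|>1/k$ occur with probability $O(k^{21}k^{-24}k^{1/2})$. Altogether $\PP(\cR(E)\cap\cR(E')\neq\varnothing)=O(k^{-c})$. Given $(Q,\alpha)$, this event has probability at least $\sup_\eta\sP(\eta\in\cR(E))^2$, and (a) follows.
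\end{proof}

\begin{proof}[Proof of (b)]
Expand the square and integrate over $E$ first. By Weyl's law the diagonal terms contribute at most $\|f\|^2/\pi$ in the limit. The other terms cancel, provided that the pair correlation is Poissonian:
\begin{equation}\label{eq:pair}
X^{-3/2}\sum_{\xi\ne\xi'}w\big(q(\xi)/X\big)\,h\big(\sqrt X(q(\xi)-q(\xi'))\big)\longrightarrow\int w\rho^2\int h.
\end{equation}
This is vague convergence of positive measures on $(0,\infty)\times\R$. It is therefore enough to treat countably many smooth, compactly supported $w$ and $h$.

The left side of \eqref{eq:pair} is the Riemann sum $S=k^{-6}\sum_{\theta\ne\theta'}F(\theta,\theta')$ of
\[
F(\theta,\theta')=w(\tilde q(\theta))\,k^3h(k^3\ell),\qquad\ell=v\cdot(2Qp+b),\quad v=\theta-\theta',\quad p=\tfrac12(\theta+\theta').
\]
The integral $\bar S=\iint F$ converges to the right side. Since $\E|F|\le C/|v|$, smoothly removing the region $|v|\le\eps$ changes $S$ and $\bar S$ by $O(\eps^2)$ in mean. We remove it. Then $\E(S-\bar S)^2$ is the integral of $\Psi=\E[F(\theta_1,\theta_1')F(\theta_2,\theta_2')]$ against the tensor square of the difference between normalized lattice measure and Lebesgue measure.

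Let $\mathsf d=|p_1-p_2|+|v_1\times v_2|$. The linear forms $\ell_1,\ell_2$ in $(Q,b)$ satisfy $|\ell_1\wedge\ell_2|\ge c\eps^2\mathsf d$, as one sees after the substitution $b\mapsto b-2Qp_1$. Hence $|\Psi|\le C\eps^{-2}\min(k^3,1/\mathsf d)$. For $t\ge1/k$, the set $\{\mathsf d\le t\}$ has measure $O(\eps^{-2}t^5)$ under each of the product measures involved. It therefore contributes $O(\eps^{-4}(t^4+k^{-2}))$. On $\{\mathsf d\ge t/2\}$, we use $\ell_1,\ell_2$ as two of the nine integration variables and find $|\Psi|+|\nabla\Psi|\le C(\eps t)^{-C}$. This region contributes $O((\eps t)^{-C}/k)$. The choice $t=\eps^2$, $\eps=k^{-c}$ with $c$ small gives a power saving, and \eqref{eq:pair} follows.
\end{proof}

\section{Step 2: From fixed scatterers to independent vectors}

Fix $K$, and fix $(Q,\alpha)$ as in Proposition \ref{prop:shell}. List $W(E)$ in order of increasing $a_\xi$. For $x=(x_1,\dots,x_K)$, the \emph{local data} at $E$ are
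\[
u=E/X,\qquad a=(a_\xi)_{\xi\in W(E)},\qquad y_j=\big(e(-\xi\cdot x_j)\big)_{\xi\in W(E)}\quad(1\le j\le K).
\]
They lie in a disjoint union of compact spaces indexed by $|W(E)|$. Their laws under $\sP$ are tight by Weyl's law.

\begin{prop}\label{prop:product}
For almost every $x$ and every $\Lambda$, each limit point of the law of the local data is a mixture of laws under which $u$ and $a$ are constant and $y_1,\dots,y_K$ are independent and admissible.
\end{prop}

\begin{proof}
Fix $\eps>0$ and finitely many continuous, compactly supported functions of the local data, bounded by one. Write $\phi(E,x)$ for any of them and put $\Phi(x)=\sE\phi(E,x)$. Let $S=\lceil C\log\log X\rceil$ with $C$ large. By Hoeffding's inequality and Fubini's theorem, there are energies $E_1,\dots,E_S$ such that
\[
\Big|\Phi(x)-\frac1S\sum_{s\le S}\phi(E_s,x)\Big|\le\eps
\]
for each of our functions and all $x$ outside a set $\mathcal N$ of measure at most $(\log X)^{-6}$.

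The functions vanish when $|W(E)|$ exceeds a constant. So the sample averages involve only $O(S)$ characters $e(\xi\cdot x_j)$ of each $x_j$. Partition the circle into short arcs, and partition $\T^3$ into cells according to the arcs containing these characters. There are at most $(\log X)^{C'}$ cells. On a product of $K$ cells, the sample averages vary by at most $\eps$.

Discard $\mathcal N$, all products having a factor of measure less than $(\log X)^{-C'-3}$, and all products of which $\mathcal N$ fills a fraction exceeding $(\log X)^{-3}$. The discarded measure is $O((\log X)^{-3})$. Hence almost every $x$ is discarded for only finitely many $X$. If $x$ is not discarded, let $\nu_j$ be the uniform distribution on the cell of $x_j$. For large $X$,
\begin{equation}\label{eq:cell}
\Big|\Phi(x)-\int\Phi\,d\nu_1\cdots d\nu_K\Big|\le4\eps.
\end{equation}
By Proposition \ref{prop:shell}(a) and Parseval's identity,
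\begin{equation}\label{eq:parseval}
\sE\sum_{\eta\in\cR(E)}|\hat\nu_j(\eta)|^2\le X^{-c}(\log X)^{C'+3}\longrightarrow0.
\end{equation}

By a diagonal argument we may let $\eps\to0$ and exhaust a countable dense family of functions, slowly enough that the left side of \eqref{eq:parseval} still tends to zero. Let $\mu_j(E)$ be the law of $y_j$ when $x_j$ is drawn from $\nu_j$. Pass to a subsequence along which $(u,a,\mu_1,\dots,\mu_K)$ converges in law. By \eqref{eq:cell}, the local data at the fixed point $x$ converge to the resulting mixture of products $\mu_1\otimes\dots\otimes\mu_K$. Each moment in \eqref{eq:adm} is either identically one or of the form $\hat\nu_j(\eta)$ with $\eta\in\cR(E)$. So the limiting $\mu_j$ are admissible with $\chi=1$.
\end{proof}

From now on $x$ is as in Proposition \ref{prop:product}, with distinct entries. We record a law of large numbers:
\begin{equation}\label{eq:lln}
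\limsup_{X\to\infty}\sE\Big|\sum_\xi f(a_\xi)e(\xi\cdot(x_j-x_l))-\frac{\delta_{jl}}\pi\int f(a)\,da\Big|\le\|f\|.
\end{equation}
For $j=l$ this is Proposition \ref{prop:shell}(b), which also makes the sums uniformly integrable. For $j\ne l$, take $\Lambda$ large. Under a limit law the second moment of the sum is $\E\sum|f(a_\xi)|^2\le\|f\|^2$. Finally, Weyl's law gives $\limsup_X\sE\sum_{|a_\xi|>T}a_\xi^{-2}\le C/T$. So in \eqref{eq:lln} compact support may be replaced by $f=O(a^{-2})$.

\section{Step 3: Reduction to a finite matrix}

\subsection{Stability}
We will compare configurations through identities of the form \eqref{eq:trace}.

\begin{lm}\label{lm:stable}
Fix $C_0$, a matrix size, and a closed disc $\cU$ in the upper half-plane $\C_+$. Consider configurations which satisfy
\[
\sum_\lambda\Im(\lambda-z)^{-1}=\Im\big(m(z)-\tr A(z)^{-1}A'(z)\big),\qquad z\in\cU,
\]
where $m$ and the matrix $A$ are holomorphic on $\C_+$ with $\Im A\ge0$. Assume $\Im m\le C_0$ and $C_0^{-1}\le\Im A\le C_0$ on $\cU$. Then the configuration is a uniformly continuous function of $(m,A)$, with respect to the supremum norm on $\cU$.
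\end{lm}

\begin{proof}
On $\cU$ we have $\|A^{-1}\|\le C_0$ and $\|A'\|\le C$. So the left sides are bounded on $\cU$, and for close pairs $(m,A)$ they are close on a smaller disc. Nonnegative harmonic functions on $\C_+$ with a common bound on $\cU$ form a compact family. They are determined by their values on any disc, and their locally uniform convergence implies vague convergence of their boundary measures.
\end{proof}

\subsection{Removing the distant levels}
Let $t=\tau_K/\pi\rho(E)$, which differs from one for almost every $E$, and define
\begin{equation}\label{eq:finite}
\mathsf H=\diag(a)+\sum_{j<K}y_jy_j^*+(1-t)^{-1}y_Ky_K^*.
\end{equation}

\begin{prop}\label{prop:reduce}
The distance between the spectrum of $\mathsf H$ and the configuration \eqref{eq:config} of $\cH_K$ tends to zero in $\sP$-probability as $X\to\infty$ and then $\Lambda\to\infty$, uniformly in $\tau_K$.
\end{prop}

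\begin{proof}
All limits below are taken in this order. Let $g(z)$ be the matrix $(g_z(x_j-x_l))_{jl}$, and put $\eta_0=\Lambda/\sqrt X$. We first show that
\begin{equation}\label{eq:far}
\frac{g(E+\ii\eta_0)}{\pi\rho(E)}\longrightarrow\ii\quad\text{in probability.}
\end{equation}
For a unit vector $v\in\C^K$ let $f(z)=X^{-1/2}(v^*g(z)v-\ii\pi\rho(z))$. By \eqref{eq:gdiff}, $\Im f$ is the Poisson integral of $\pi X^{-1/2}\sigma$, where
\[
\sigma=\sum_\xi\Big|\sum_jv_je(-\xi\cdot x_j)\Big|^2\delta_{q(\xi)}-\rho(E)\,dE.
\]
Let $\omega$ be the harmonic measure of $\{\Im z>\eta_0\}$ at $z_0=\ii(\eta_0+X)$. It is a Cauchy law of width $X$, so it dominates a multiple of $\sP$. Kolmogorov's inequality for conjugate functions \cite[Chapter III]{Garnett} states that
\[
\omega(|f-f(z_0)|>\delta)\le\frac C\delta\int|\Im f|\,d\omega,
\]
and $f(z_0)\to0$ by \eqref{eq:images}.

By Weyl's law, the part of $\sigma$ outside $[X/M,MX]$ contributes $O(M^{-1/2})$ to the last integral. We convolve the remaining part with a continuous probability density of width $\sqrt{\Lambda/X}$. Such a convolution changes the Poisson kernel at height $\eta_0$ by $O(\Lambda^{-1/2})$ in $L^1$. By \eqref{eq:lln} on finitely many dyadic ranges, the convolved measure has total variation $O_M(\Lambda^{-1/4}X^{3/2})$ for large $X$. So the integral is at most $CM^{-1/2}+C_M\Lambda^{-1/4}$ for large $X$. Polarization gives \eqref{eq:far}.

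Now rescale: $\hat g(z)=g(E+z/\pi\rho(E))/\pi\rho(E)$. Let $Y=(y_1,\dots,y_K)$ and $w=\ii\pi\rho(E)\eta_0$. By \eqref{eq:gdiff},
\[
\hat g_{jl}(z)-\big[Y^*(\diag(a)-z)^{-1}Y\big]_{jl}=\hat g_{jl}(w)+\sum_\xi\varphi_z(a_\xi)e(\xi\cdot(x_j-x_l)),
\]
where $\varphi_z(a)=\one_{a\notin[-e^\pi\Lambda,\Lambda]}(a-z)^{-1}-(a-w)^{-1}$. For $z$ in a compact set, replacing $\varphi_z$ by $\varphi_0$ costs $O(1/\Lambda)$ in mean. We have $\|\varphi_0\|=O(\Lambda^{-1/2})$ and $\frac1\pi\int\varphi_0=1-\ii$. By \eqref{eq:lln} and \eqref{eq:far}, the right side tends to $\delta_{jl}$ in probability, locally uniformly in $z$.

We apply Lemma \ref{lm:stable}. By \eqref{eq:trace}, the configuration \eqref{eq:config} corresponds to $m=\hat g_{11}$ and $A=\hat g-\diag(\tau_j/\pi\rho(E))$. The spectrum of $\mathsf H$ corresponds to
\[
m=1+\tr(\diag(a)-z)^{-1},\qquad A=\diag(1,\dots,1,1-t)+Y^*(\diag(a)-z)^{-1}Y.
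\]
The difference of the two pairs does not involve $\tau_K$, and it tends to zero locally uniformly. For large fixed $\eta$, \eqref{eq:lln} shows that $\Im\hat g(\ii\eta)$ is close to the identity with probability close to one. The hypotheses of the lemma then hold on $\cU=\{|z-\ii\eta|\le1\}$.
\end{proof}

\section{Step 4: Local law and central limit theorem}

We turn to Theorem \ref{thm:matrix}. Constants do not depend on $K$, on the matrix size, or on the admissible laws, and $n$ always exceeds a large absolute constant. A \emph{probe} is an admissible vector independent of all other variables in the expression at hand. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. By \eqref{eq:adm},
\begin{equation}\label{eq:cov}
\E(y^*Ay-\tr A)(y^*By-\tr B)=\tr AB-\chi\sum_aA_{aa}B_{aa}.
\end{equation}
For probes $y,y'$ this gives the following bounds, which we use freely:
\begin{equation}\label{eq:four}
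\begin{gathered}
\E|y^*Ay-\tr A|^2\le\|A\|_2^2,\qquad\E|v^*y|^4\le2|v|^4,\\
\E|y^*Ay'|^2=\|A\|_2^2,\qquad \E|y^*Ay'|^4\le2\|A\|_2^4+2\|A^*A\|_2^2.
\end{gathered}
\end{equation}
We also use the Ward identity $|(H-z)^{-1}v|^2=\Im\big(v^*(H-z)^{-1}v\big)/\Im z$.

We add the vectors in decreasing order of their index, and lower the spectral parameter as we go. Put $\cF_n=\sigma(y_j:j>n)$ and
\begin{gather*}
H_n=H_K+\sum_{j>n}y_jy_j^*,\qquad m_n(z)=1+\tr(H_n-z)^{-1},\\
G_n=(H_n-\ii n)^{-1},\qquad R_n=(H_n-\ii(n-1))^{-1},\qquad\beta_n=1+y_n^*R_ny_n.
\end{gather*}
Since $G_{n-1}=R_n-\beta_n^{-1}R_ny_ny_n^*R_n$ and $R_n-G_n=-\ii R_nG_n$, we have
\begin{equation}\label{eq:step}
G_{n-1}-G_n=M_n-B_n+R_n^2G_n,
\end{equation}
where
\[
M_n=\ii R_n(y_ny_n^*-1)R_n,\qquad B_n=(\beta_n^{-1}+\ii)R_ny_ny_n^*R_n.
\]
The matrix $B_n$ has rank one, and the Ward identity gives $\|B_n\|\le|\beta_n-\ii|/(n-1)$.

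\subsection{The trace}
Let $\cT_n\in\cF_n$ be the event that, for all $n\le j\le K$,
\[
\sup_{D_j}|m_j-\ii|\le j^{-0.3}\qquad\text{and}\qquad|m_j(\ii j)-\ii|\le j^{-1/2}+K^{-1/3}.
\]
The first condition at $j=n$, Cauchy's estimate and \eqref{eq:four} imply, conditionally on $\cF_n$,
\begin{equation}\label{eq:onT}
\begin{gathered}
n\|R_n\|_2^2=1+O(n^{-0.3}),\qquad|\tr R_n^2|\le Cn^{-1.3},\\
\|\beta_n-\ii\|_{L^2}\le Cn^{-0.3},\qquad\E|\beta_n-\ii|\one_{|\beta_n-\ii|>1/2}\le C/n.
\end{gathered}
\end{equation}

\begin{lm}[Local law]\label{lm:local}
We have $\PP(\cT_n^c)\le Cn^{-0.1}$. On $\cT_n$, for $2n\le\eta\le K$,
\begin{equation}\label{eq:tail}
\frac14\le\Im m_n(\ii\eta)\le2,\qquad\sum_{\lambda\in\operatorname{spec}H_n,\ |\lambda|>\eta}\lambda^{-2}\le\frac4\eta.
\end{equation}
\end{lm}

\begin{proof}
Let $\eps_j=\sup_{D_j}|m_j-\ii|$ and suppose that $\eps_j\le1/10$. By Harnack's inequality, $\Im m_j$ is of order one on $|z-\ii j|\le3j/4$. With $\beta(z)=1+y_j^*(H_j-z)^{-1}y_j$, we have $m_{j-1}=m_j-\beta'/\beta$ and $|\beta'/\beta|\le1/\Im z$. On that disc the holomorphic function
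\[
\frac{\beta'}\beta-\frac{m_j'}{m_j}=\frac{\beta'-m_j'}{m_j}-\frac{\beta'}\beta\,\frac{\beta-m_j}{m_j}
\]
has conditional $L^2$ norm $O(j^{-3/2})$. By the mean value property, so does its maximal modulus $e_j$ on $D_{j-1}$. For $z\in D_{j-1}$, Taylor's formula gives
\[
\big|m_{j-1}(z)-m_j\big(z-1/m_j(z)\big)\big|\le e_j+Cj^{-2}.
\]
Here $|m_j(z)-\ii|\le\eps_j+C/j$. Hence $|-1/m_j(z)-\ii|\le1/2$ and $z-1/m_j(z)\in D_j$. Thus $\eps_{j-1}\le\eps_j+e_j+Cj^{-2}$.

Set $e_j=0$ if $\eps_j>1/10$. By Markov's inequality at dyadic values of $l$, we have $\sum_{j>l}e_j\le l^{-1/3}$ for all $l\ge n$ with probability $1-O(n^{-1/6})$. Downward induction from \eqref{eq:base} then gives the first condition of $\cT_n$.

For the second condition, take the trace of \eqref{eq:step} at the steps where the first one holds. The $\tr M_j$ are martingale differences of $L^2$ norm $O(j^{-3/2})$, and $|\tr R_j^2G_j|\le Cj^{-2}$. Splitting according to whether $|\beta_j-\ii|\le1/2$, we get from \eqref{eq:onT} that
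\[
\E|\tr B_j|\le2\|\beta_j-\ii\|_{L^2}\|y_j^*R_j^2y_j\|_{L^2}+Cj^{-2}\le Cj^{-1.6}.
\]
By Doob's inequality, the largest partial sum down to $l$ has mean $O(l^{-0.6})$. Markov's inequality at dyadic $l$ completes the bound on $\PP(\cT_n^c)$.

Finally let $j=\lceil2\eta/3\rceil$. Then $\ii\eta\in D_j$ and $|m_n(\ii\eta)-m_j(\ii\eta)|\le(j-n)/\eta\le2/3$. This proves the first part of \eqref{eq:tail}, which implies the second.
\end{proof}

\subsection{Matrix elements}
The tail bounds in (b) below improve on \eqref{eq:four} only by a factor $o(1)$. This is what a union bound over $L$ vectors will require.

\begin{lm}[Central limit theorem]\label{lm:clt}
Let $L\to\infty$ and $K/L\to\infty$, and let $y,y'$ be probes.
\begin{enumerate}[label=(\alph*)]
\item For $a,b\in\C$, the variable $\sqrt L\,y^*(aG_L+bG_L^*)y'$ converges in law to a circular complex Gaussian of variance $|a|^2+|b|^2$.
\item For every $\delta>0$,
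\[
\E\one_{\cT_L}\min(|y^*G_Ly'|,1)^6=o(L^{-2}),\qquad\PP\big(\cT_L,\ |y^*G_Ly-\tr G_L|>\delta\big)=o(L^{-1}).
\]
\end{enumerate}
\end{lm}

\begin{proof}
In this proof each term of \eqref{eq:step} is multiplied by $\one_{\cT_n}$. On $\cT_L$ we have $G_L=\sum_{n>L}M_n+Z$, where $Z=G_K+\sum_{n>L}(R_n^2G_n-B_n)$. We claim that
\begin{equation}\label{eq:Z}
\E\|Z\|_2\le C(K^{-1/2}+L^{-0.8})=o(L^{-1/2}).
\end{equation}
Indeed, $\|R_n^2G_n\|_2\le Cn^{-5/2}$. The martingale part of $\sum B_n$ is controlled by $\E\|B_n\|_2^2\le Cn^{-2.6}$. For its drift, let $\|A\|_2=1$. As in the previous proof, conditionally on $\cF_n$,
\[
\E|\tr AB_n|\le Cn^{-0.3}\big(|\tr AR_n^2|+\|R_nAR_n\|_2\big)+Cn^{-2}\le Cn^{-1.8}.
\]
So $\|\E[B_n|\cF_n]\|_2\le Cn^{-1.8}$, and \eqref{eq:Z} follows.

(a) By \eqref{eq:Z} it suffices to treat $\sum_{n>L}y^*(aM_n+bM_n^*)y'$. This is a martingale when $y,y'$ are revealed first. With $R=R_n$, its increment is $y_n^*Ay_n-\tr A$, where
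\[
A=\ii a\,Ry'y^*R-\ii b\,R^*y'y^*R^*.
\]
We compute its conditional second moments from \eqref{eq:cov}, with errors measured in $L^1$. First, $n|Ry|^2$ and $n|Ry'|^2$ equal $1+O(n^{-0.3})$. The cross term in $\|A\|_2^2$ is bounded by $C|y^*R^2y|\,|y'^*R^2y'|=O(n^{-2.6})$. Next, $\tr A^2$ is a combination of the squares of $y^*R^2y'$, $y^*RR^*y'$ and $y^*R^{*2}y'$, so it is $O(n^{-3})$. Finally $\E\sum_c|A_{cc}|^2\le C\|RR^*\|_2^2=O(n^{-3})$. Thus $L$ times the sum of the conditional variances tends to $|a|^2+|b|^2$ in probability. The corresponding sum without absolute values tends to zero.

On $\{|Ry_n|^2\le2/n\}$, the product $(y^*Ry_n)(y_n^*Ry')$ has fourth moment $O(n^{-4})$. On the complement its second moment is at most $C\operatorname{Var}|Ry_n|^2=O(n^{-3})$. The same holds with $R^*$, and $\E|\tr A|^2=O(n^{-3})$. This gives the Lindeberg condition. The martingale central limit theorem \cite[Corollary 3.1]{HH} now proves (a).

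(b) By \eqref{eq:four}, the variable $\zeta=\one_{\cT_L}\sqrt L\,y^*G_Ly'$ satisfies $\E|\zeta|^4\le2+o(1)$. Its Gaussian limit has fourth moment exactly $2$. Therefore $|\zeta|^4$ is uniformly integrable, and the first claim follows.

For the second claim let $d_n=y^*M_ny$, so that $\E|d_n|^2\le Cn^{-2}$. Fix $S>1$ and $\eps>0$. Apply the uniform integrability to the pair $(y,y_n)$ at the scales $L<n\le SL$. Since $\|R_n-G_n\|_2\le Cn^{-3/2}$ and $\|y^*R_n^2y\|_{L^2}=o(1/n)$, the variables $L^2|d_n|^2$ are uniformly integrable too. So for these $n$, we can split $d_n$ into a martingale difference bounded by $C_{S,\eps}/L$ and one of $L^2$ norm at most $\eps/L$.

The sum of the bounded parts exceeds $\delta/4$ with probability $O(L^{-2})$, by Azuma's inequality. The rest of $\sum_{n>L}d_n$ has variance at most $C(S\eps^2+1/S)/L$. The sum $\sum\tr M_n$ has variance $O(L^{-2})$. On the event $\|Z\|_2\le\eps L^{-1/2}$, the variance of $y^*Zy-\tr Z$ is at most $\eps^2/L$. The complementary event lies in $\cF_L$ and has probability $o(1)$. On it we apply Chebyshev's inequality directly to $y^*G_Ly$, which contributes $o(1/L)$. Now let $\eps\to0$ and then $S\to\infty$.
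\end{proof}

\section{Step 5: High moments and Gaussian overlaps}

\subsection{A martingale inequality}
We need a form of Burkholder's inequality \cite{Burkholder} which ignores the jump at the stopping time.

\begin{lm}\label{lm:burk}
Let $S_k=\sum_{j\le k}d_j$ be a square-integrable martingale with predictable quadratic variation $V_k$, and let $\tau$ be a stopping time. For $p\ge2$,
\[
\E\max_{k<\tau}|S_k|^p\le C_p\,\E\max_{k<\tau}\big(V_k^{1/2}+|d_k|\big)^p.
\]
\end{lm}

\begin{proof}
Let $S^*=\max_{k<\tau}|S_k|$ and $U=\max_{k<\tau}(V_k^{1/2}+|d_k|)$. Let $\nu$ be the first $k$ with $|S_k|>\lambda$. The event $\{S^*>\lambda\}=\{\nu<\tau\}$ is known at time $\nu$. If $S^*>2\lambda$ and $U\le\delta\lambda$, then the martingale $\sum_{\nu<j\le k}d_j\one_{V_j\le\delta^2\lambda^2}$ reaches modulus $(1-\delta)\lambda$. By Doob's inequality,
\[
\PP(S^*>2\lambda,\ U\le\delta\lambda)\le\delta^2(1-\delta)^{-2}\PP(S^*>\lambda).
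\]
Choose $\delta$ small in terms of $p$, integrate against $\lambda^{p-1}d\lambda$ over $[0,\lambda_0]$, and let $\lambda_0\to\infty$.
\end{proof}

\subsection{Propagation of moments}
Fix a starting index $J\le\sqrt K$. For $n\le J$ put
\begin{gather*}
I_n(v)=v^*(\Im G_n)v,\qquad\Omega_n(v,y)=|v^*G_ny|+|y^*G_nv|,\\
\cB_n(y)=\big\{|1+y^*G_jy-\ii|\le\tfrac14\text{ for }n\le j\le J\big\},\qquad\cA_n=\cT_n\cap\bigcap_{n<j\le J}\cB_j(y_j).
\end{gather*}
We have $\cA_n\in\cF_n$, and $|\beta_j-\ii|\le1/2$ on $\cA_{j-1}$.

Let $u,v$ be vectors which, together with $\cF_J$, are independent of $y_{n+1},\dots,y_J$, and include them in the filtration. Let $\cE_J\supset\cE_{J-1}\supset\cdots$ be adapted events with $\cE_j\subset\cA_j$. We claim that, for $p\ge2$,
\begin{equation}\label{eq:star}
\begin{split}
\E\max_{n\le j\le J}\one_{\cE_j}|u^*(G_j-G_J)v|^p\le C_p\sum_{j=n+1}^J\E\Big[&n^{\frac{1-p}2}j^{-\frac32}\one_{\cE_j}\big(I_j(u)I_j(v)\big)^{p/2}\\
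&+\one_{\cE_{j-1}}|u^*R_jy_j|^p|y_j^*R_jv|^p\Big].
\end{split}
\end{equation}
To see this, let $\gamma_j=-\beta_j^{-1}\one_{|\beta_j-\ii|\le1/2}$. On $\cA_{j-1}$, the increment $G_{j-1}-G_j$ equals
\[
N_j=R_j(\gamma_jy_jy_j^*-\ii)R_j+R_j^2G_j.
\]
On $\cT_j$ we have $\|\gamma_j-\ii\|_{L^2}\le2\|\beta_j-\ii\|_{L^2}\le Cj^{-1/2}$, by the second condition in $\cT_j$ and $j\le\sqrt K$. Hence, averaging over $y_j$,
\begin{equation}\label{eq:drift}
|\E\,u^*N_jv|\le Cj^{-3/2}\sqrt{I_j(u)I_j(v)},\qquad\E|u^*N_jv|^2\le Cj^{-2}I_j(u)I_j(v).
\end{equation}
Apply Lemma \ref{lm:burk} to the centered variables $\one_{\cE_j}u^*N_jv$, stopped when $\cE_j$ first fails. Bound the largest jump by the sum of $p$th powers, and apply H\"older's inequality to the drift and to the quadratic variation. This gives \eqref{eq:star}.

Given $v$, let $\cA_n^v$ be the part of $\cA_n$ on which $\Omega_J(v,y_j)\le3$ for all $n<j\le J$. For a probe $y$, let $\cA_n^v(y)=\cA_n^v\cap\cB_n(y)\cap\{\Omega_J(v,y)\le3\}$.

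\begin{lm}\label{lm:prop}
Let $v$ be as above with $I_J(v)\le2$, and let $p\ge2$. Let $\delta$ be the supremum of $\E\one_{\cT_J}\min(\Omega_J(v,y),3)^{2p}$ over probes $y$. Then
\begin{gather}
\E\one_{\cA_n^v}I_n(v)^p\le C_p,\qquad\E\one_{\cA_n^v(y)}\Omega_n(v,y)^{2p}\le C_p(\delta+n^{-p}),\label{eq:p1}\\
\E\max_{n\le j\le J}\one_{\cA_j^v}|v^*(G_j-G_J)v|^p\le C_p(J\delta+n^{-p/2}).\label{eq:p2}
\end{gather}
The first bound also holds conditionally on $\cF_J$.
\end{lm}

\begin{proof}
Let $\mathsf a_n=\max_{j\ge n}\E\one_{\cA^v_j}I_j(v)^p$ and $\mathsf b_n=\sup_y\E\one_{\cA_n^v(y)}\Omega_n(v,y)^{2p}$. By \eqref{eq:four}, we have $\mathsf b_J\le\delta\le C_pJ^{-2}$. Note that $\cA_{j-1}^v\subset\cA_j^v(y_j)$, and that $|u^*(R_j-G_j)v|\le Cj^{-1}\sqrt{I_j(u)I_j(v)}$ for all $u$. Hence
\begin{equation}\label{eq:pivot}
\E\one_{\cA^v_{j-1}}\big(|v^*R_jy_j|+|y_j^*R_jv|\big)^{2p}\le C(\mathsf b_j+j^{-2p}\mathsf a_j).
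\end{equation}

On $\cA_{j-1}\cap\cB_{j-1}(y)$, the numbers $\zeta=y^*R_jy_j$ and $\zeta'=y_j^*R_jy$ are bounded by a constant. Indeed, both $\zeta\zeta'=\beta_j\,y^*(R_j-G_{j-1})y$ and $\zeta-\overline{\zeta'}=2\ii\,y^*(\Im R_j)y_j$ are bounded there. So on this event the $2p$th moments of $\zeta$ and $\zeta'$ with respect to $y$ are controlled by the fourth moments, which are at most $2|R_jy_j|^4\le Cj^{-2}$.

Apply \eqref{eq:star} with exponent $2p$ to the pairs $(v,y)$ and $(y,v)$, with $\cE_j=\cA_j^v(y)$. In the last term integrate over $y$ first, and then use \eqref{eq:pivot}. We obtain
\[
\mathsf b_n\le C(\delta+n^{-p}\mathsf a_{n+1})+C\sum_{j>n}j^{-2}\mathsf b_j.
\]
Gronwall's inequality gives $\mathsf b_n\le C(\delta+n^{-p}\mathsf a_{n+1})$. Next apply \eqref{eq:star} with exponent $p$ to $(v,v)$, with $\cE_j=\cA_j^v$. By \eqref{eq:pivot}, the left side of \eqref{eq:p2} is at most
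\[
CJ\delta+C\sum_{j>n}\big(n^{\frac{1-p}2}j^{-\frac32}+j^{-p}\big)\mathsf a_j.
\]
In particular $\mathsf a_n\le C+C\sum_{j>n}j^{-3/2}\mathsf a_j$, so $\mathsf a_n\le C$ by Gronwall's inequality. All three bounds follow. The argument is unchanged if we condition on $\cF_J$.
\end{proof}

From now on, $\cA_n$ is defined with $J=\lfloor\sqrt K\rfloor$.

\begin{cor}\label{cor:moments}
Let $p\ge3$.
\begin{enumerate}[label=(\alph*)]
\item For fixed $n$, we have $\limsup_K\PP(\cA_n^c)\le Cn^{-0.1}$.
\item For fixed $L$ and probes $y,y'$, we have $\limsup_K\E\one_{\cA_L}\min(\Omega_L(y',y),4)^{2p}\le C_pL^{-p}$.
\item For $n<L\le J$ and every $\cF_L$-measurable $v$,
\[
\E[\one_{\cA_n}I_n(v)^p\,|\,\cF_L]\le C_p(|v|^2/L)^p,\qquad\E[\one_{\cA_n}I_n(v)\,|\,\cF_L]\le CI_L(v).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Let $v=y'$ if $|1+y'^*G_Jy'-\ii|\le1/8$, and $v=0$ otherwise. We use Lemma \ref{lm:clt}(b) at scale $J$. On $\cT_J$, the second alternative has probability $o(1/J)$, and each event $\Omega_J(v,y_j)>3$ has probability $o(J^{-2})$. Also $\delta=o(J^{-2})$. By \eqref{eq:p2} and Markov's inequality,
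\begin{equation}\label{eq:survive}
\PP\big(\cA_l\setminus(\{v=y'\}\cap\cA_l^v\cap\cB_l(y'))\big)\le o(1/J)+C_pl^{-p/2},
\end{equation}
uniformly in $l\le J$ and in the law of $y'$. The event $\cT_n\setminus\cA_n$ is contained in the union of the events $\cA_l\setminus\cB_l(y_l)$ over $n<l\le J$. Summing \eqref{eq:survive} and using Lemma \ref{lm:local} proves (a).

For (b), use \eqref{eq:p1} on $\{v=y'\}\cap\cA_L^v(y)$. The rest of $\cA_L$ has probability $o(1)+C_pL^{-p}$, by \eqref{eq:survive} for both $y$ and $y'$ with $2p$ in place of $p$.

For the first bound in (c), we may assume $|v|^2=L$. Use Lemma \ref{lm:prop} with starting index $L$, which only enlarges $\cA_n$. We have $I_L(v)\le1$. On $\cB_j(y_j)$ we have $\Omega_L(v,y_j)\le2|v|\,|G_Ly_j|\le\sqrt5$, so the extra conditions defining $\cA_n^v$ hold automatically. For the second bound, note that
\[
\one_{|\beta_j-\ii|\le1/2}\,I_{j-1}(v)\le I_j(v)+\Im(v^*N_jv).
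\]
Indeed, when the indicator vanishes, the right side is at least $(1-C/j)I_j(v)\ge0$. By \eqref{eq:drift}, step $j$ increases the expectation by a factor of at most $1+Cj^{-3/2}$.
\end{proof}

\subsection{Two independent copies}
We multiply each $y_j$ by an independent uniform phase. This changes neither the matrices nor admissibility. Fix $n$ and $T$. On $\cT_n$, the number of eigenvalues of $H_n$ in $[-T,T]$ is at most a constant $r=r(n,T)$. Let $u_1,\dots,u_r$ be an $\cF_n$-measurable choice of orthonormal eigenvectors for them, padded with zeros. Let $g_1,\dots,g_n$ be independent standard complex Gaussian vectors.

\begin{prop}[Gaussian overlaps]\label{prop:overlap}
Let $F$ be $\cF_n$-measurable with $0\le F\le\one_{\cA_n}$, and let $\phi$ be bounded and continuous on $\C^{rn}$. As $K\to\infty$,
\[
\E\,F\,\phi\big((u_a^*y_j)_{a\le r,\,j\le n}\big)-\E\,F\,\phi\big((u_a^*g_j)_{a\le r,\,j\le n}\big)\longrightarrow0.
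\]
\end{prop}

\begin{proof}
Let $L=L(K)\to\infty$ so slowly that $\PP(\cA_L)\to1$ and that the bounds of Corollary \ref{cor:moments}(b) hold for each $p$, with larger constants.

\emph{Localization.} Fix $S\ge2$, and let $\Pi$ be the spectral projection of $H_L$ onto $\{|\lambda|>SL\}$. We have $|u_a^*v|^2\le C_{n,T}I_n(v)$ for all $v$. Sum the second bound of Corollary \ref{cor:moments}(c) over the eigenvectors $v$ of $H_L$ in the range of $\Pi$. By \eqref{eq:tail}, this gives $\E\one_{\cA_n}|\Pi u_a|^2\le C_{n,T}/S$. It therefore suffices to prove the claim for fixed $S$, with $(1-\Pi)u_a$ in place of $u_a$. Set
\[
V=(L\Im G_L)^{1/2},\qquad c_a=V^{-1}(1-\Pi)u_a.
\]
The overlaps are now $c_a^*Vy_j$, and $\|V^{-2}(1-\Pi)\|\le1+S^2$.

\emph{The tensor of a probe.} For a probe $y$ and an integer $p\ge1$, let
\[
\mathbf T_p(y)=\E\big[\one_{I_L(y)\le2}\,(Vyy^*V)^{\otimes p}\,\big|\,\cF_L\big].
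\]
On $\cT_L$ the cutoff fails with probability $O(1/L)$. For independent probes,
\[
\tr\mathbf T_p(y)\mathbf T_p(y')=\E\big[\one_{I_L(y)\le2}\one_{I_L(y')\le2}\,|L\,y^*(\Im G_L)y'|^{2p}\,\big|\,\cF_L\big].
\]
Under the cutoffs, $|y^*(\Im G_L)y'|\le\frac12\min(\Omega_L(y',y),4)$. By Lemma \ref{lm:clt}(a) and Corollary \ref{cor:moments}(b), the expectation of this trace on $\cA_L$ is therefore $(p!+o(1))(L/2)^p$, whatever the two laws are. Expanding the square gives
\[
\E\one_{\cA_L}\|\mathbf T_p(y_j)-\mathbf T_p(g_j)\|_2^2=o(L^p).
\]
Moreover $\|\mathbf T_p(g_j)\|_2^2\le C_p(\tr V^4)^p\le C_pL^p$ on $\cT_L$, by the moment bound for Gaussian bilinear forms. By a diagonal argument and telescoping, there is an event in $\cF_L$ of probability $1-o(1)$ on which, for all fixed $p_1,\dots,p_n\ge0$ with sum $p$,
\begin{equation}\label{eq:tensor}
\Big\|\bigotimes_{j\le n}\mathbf T_{p_j}(y_j)-\bigotimes_{j\le n}\mathbf T_{p_j}(g_j)\Big\|_2=o(L^{p/2}).
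\end{equation}
We may assume that $F$ vanishes off this event.

\emph{The tensor of the eigenvectors.} Consider a monomial in the overlaps and their conjugates, multiplied by $F$ and by the $n$ cutoffs. By phase invariance its expectation vanishes unless, for each $j$, it has the same degree $p_j$ in $y_j$ and in $\bar y_j$. Given $\cF_L$, the variables $F$ and $c_a$ depend only on $y_{n+1},\dots,y_L$. So the conditional expectation of the monomial is
\[
\tr\Big(\Theta\bigotimes_{j\le n}\mathbf T_{p_j}(y_j)\Big),\qquad\Theta=\E\Big[F\bigotimes_{s=1}^pc_{a_s}c_{b_s}^*\,\Big|\,\cF_L\Big],
\]
for suitable indices $a_s,b_s$. The same formula holds for the $g_j$, with the same $\Theta$.

Let primes refer to an independent copy of $y_{n+1},\dots,y_L$. Then
\[
\|\Theta\|_2^2\le\E\Big[\one_{\cA_n}\prod_{s=1}^p|c_{a_s}^*c_{a_s}'|\,|c_{b_s}^*c_{b_s}'|\,\Big|\,\cF_L\Big].
\]
Now $c_a^*c_a'=u_a^*v$, where $v=V^{-2}(1-\Pi)u_a'$ has norm at most $1+S^2$. Condition on the primed copy, and apply H\"older's inequality and the first bound of Corollary \ref{cor:moments}(c). This gives $\|\Theta\|_2^2=O(L^{-p})$.

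By \eqref{eq:tensor} and the Cauchy--Schwarz inequality, each weighted moment of the overlaps with the $y_j$ differs by $o(1)$ from that with the $g_j$. The latter moments are dominated by Gaussian moments, so their limit points determine the limiting measures. The method of moments completes the proof.
\end{proof}

\section{Step 6: Gaussian vectors and conclusion}

\subsection{The sine kernel}

\begin{prop}\label{prop:gauss}
For each $n$, let $H$ be a deterministic Hermitian matrix and let $m(z)=1+\tr(H-z)^{-1}$. Suppose that $\sup_{D_n}|m-\ii|\to0$ and $m(\ii n)=\ii+O(n^{-1/2})$. Then the eigenvalue configuration of $H+\sum_{j\le n}g_jg_j^*$ converges in law to $\Sine$ as $n\to\infty$.
\end{prop}

\begin{proof}
By unitary invariance and a small perturbation, we may take $H=\diag(a_1,\dots,a_d)$ with $a_1<\dots<a_d$. We have $d\ge\frac{3n}2\Im m(\frac{3\ii n}2)\ge n$ for large $n$. Let $\gamma_n(x)=\one_{x>0}\,x^{n-1}e^{-x}/(n-1)!$, and let $\Delta$ be the Vandermonde determinant. The ordered eigenvalues $b$ have density
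\[
\frac{\Delta(b)}{\Delta(a)}\det[\gamma_n(b_j-a_l)]_{j,l}.
\]
For $n=1$ this is the classical interlacing density; see \cite{DW}. The general case follows by iteration and Andr\'eief's identity.

This is a biorthogonal ensemble \cite{Borodin}. It is determinantal with kernel $\sum_l\gamma_n(x-a_l)P_l(y)$, where the $P_l$ are the polynomials of degree less than $d$ with $\int P_l(y)\gamma_n(y-a_j)\,dy=\delta_{jl}$. Averaging a polynomial against $\gamma_n$ applies $(1-\partial)^{-n}$. Hence $P_l$ is $(1-\partial)^n$ applied to the $l$th Lagrange polynomial for the nodes $a_j$. Put $\psi(w)=e^{-w}\prod_j(w-a_j)$. By Cauchy's formula, the kernel equals $e^{y-x}$ times
\[
\mathcal K(x,y)=\frac n{2\pi\ii}\oint_{|w-x|=n}\frac{\psi(w)}{(w-y)^{n+1}}\sum_{a_l<x}\frac{(a_l-x)^{n-1}}{\psi'(a_l)(a_l-w)}\,dw.
\]
The factor $e^{y-x}$ does not affect the process. Let $x,y$ be bounded, with $x\notin\{a_l\}$. We express the sum as an integral over the line $\Re z=x$, closed to the left, and subtract the residue at $z=w$. This gives
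\begin{equation}\label{eq:kernel}
\begin{split}
\mathcal K(x,y)={}&-\frac n{2\pi\ii}\int_{\substack{|w-x|=n\\ \Re w<x}}\frac{(w-x)^{n-1}}{(w-y)^{n+1}}\,dw\\
&+\frac n{(2\pi\ii)^2}\oint\int_{\Re z=x}\frac{\psi(w)(z-x)^{n-1}}{\psi(z)(w-y)^{n+1}}\frac{dz\,dw}{z-w}.
\end{split}
\end{equation}
With $w=x+n/s$, the first term converges to
\[
\frac1{2\pi\ii}\int_{-\ii}^{\ii}e^{(y-x)s}\,ds=\frac{\sin(x-y)}{\pi(x-y)}.
\]

For the second term let $h(\zeta)=\frac1n\log|\psi(x+n\zeta)/\psi(x+\ii n)|-\log|\zeta|$, which is symmetric under conjugation. The term is at most
\[
C\int_{|\zeta|=1}\int_{\zeta'\in\ii\R}\frac{e^{n(h(\zeta)-h(\zeta'))}}{|\zeta-\zeta'|}\frac{|d\zeta'|}{|\zeta'|}|d\zeta|.
\]
On $\C_+$, the function $h$ is the real part of a primitive of $-m(x+n\zeta)-1/\zeta$. By Vitali's theorem, $h$ converges with its derivatives, locally uniformly on $\C_+$, to $\Im\zeta-\log|\zeta|-1$. Also $\nabla h(\ii)=O(n^{-1/2})$.

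It follows that $nh(\zeta)\le C-cn|\zeta-\ii|^2$ on the upper half of the unit circle. Near the real axis we use here that $|\psi|$ increases with the imaginary part. Next, $h(\ii e^t)$ is convex in $t$, because $\eta\Im m(x+\ii\eta)$ increases with $\eta$. Its limit is $e^t-t-1$. Hence $nh(\ii e^t)\ge cn\min(t^2,|t|)-C$ for all real $t$. So the double integral is $O(n^{-1/2})$. The kernels thus converge locally uniformly to the sine kernel, and the processes converge in law.
\end{proof}

\subsection{Proof of Theorem \ref{thm:matrix}}
Fix $n$ and work on $\cA_n$. Let $Y$ have columns $y_1,\dots,y_n$, or else $g_1,\dots,g_n$. The spectrum of $H_n+YY^*$ is described as in Lemma \ref{lm:stable} by $m=m_n$ and
\[
A(z)=1+Y^*(H_n-z)^{-1}Y=m_n(z)+\sum_a\frac{(Y^*u_a)(Y^*u_a)^*-1}{\lambda_a-z},
\]
where $(\lambda_a,u_a)$ runs over all eigenpairs of $H_n$. By \eqref{eq:four} and \eqref{eq:tail}, the terms with $|\lambda_a|>T$ contribute $O(nT^{-1/2})$ in $L^2$, locally uniformly in $z$. On $\cA_n$, the function $m_n$ and the eigenvalues in $[-T,T]$ range over a compact set. Apply Proposition \ref{prop:overlap}, taking $F$ to be $\one_{\cA_n}$ times a continuous function of these. It follows that the laws of $(m,A)$ on $\cA_n$ are tight as $K\to\infty$ and have the same subsequential limits for the two choices of $Y$.

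By \eqref{eq:tail}, we have $\frac14\le\Im m_n(\ii\eta)\le2$ and $A(\ii\eta)-m_n(\ii\eta)=O(n\eta^{-1/2})$ in $L^2$. So for large fixed $\eta$, Lemma \ref{lm:stable} applies on $\{|z-\ii\eta|\le1\}$ outside an event of arbitrarily small probability. Therefore, on $\cA_n$, the distance between the laws of the two spectra tends to zero.

On $\cA_n$ and for $K\ge n^2$, we have $\sup_{D_n}|m_n-\ii|\le n^{-0.3}$ and $|m_n(\ii n)-\ii|\le2n^{-1/2}$. By Proposition \ref{prop:gauss}, the conditional law of the spectrum of $H_n+\sum_{j\le n}g_jg_j^*$ is within some $\delta_n'\to0$ of $\Sine$. Together with Corollary \ref{cor:moments}(a), this bounds the upper limit of the distance in Theorem \ref{thm:matrix} by $\delta_n'+Cn^{-0.1}$. Now let $n\to\infty$.\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $K$ is large. Take $(Q,\alpha)$ and $x$ as in Steps 1 and 2. Consider any sequence $X\to\infty$, with any couplings $\tau_K=\tau_K(X)$. Pass to a subsequence along which $\tau_K/\sqrt X$ converges in $[-\infty,\infty]$ and the local data converge in law for every $\Lambda$. The coefficient $(1-t)^{-1}$ in \eqref{eq:finite} then has a finite limit for all but at most one value of $u$. So the spectrum of $\mathsf H$ converges in law to that of the corresponding matrix built from the limiting data.

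Let $m(z)=1+\tr(\diag(a)-z)^{-1}$. By the choice of the window,
\[
1+\frac1\pi\int_{-e^\pi\Lambda}^\Lambda\frac{ds}{s-z}=\ii+O(|z|/\Lambda).
\]
By Proposition \ref{prop:shell}(b), Fatou's lemma and the mean value property, the limiting data satisfy $\E\sup_{D_{K-1}}|m-\ii|^2\le C/K$ for large $\Lambda$. Adding a multiple of $y_Ky_K^*$ changes $m(z)$ by at most $1/\Im z$. Hence $\diag(a)+(1-t)^{-1}y_Ky_K^*$ satisfies \eqref{eq:base}, with $K-1$ in place of $K$, outside an event of probability $CK^{-1/3}$.

Condition on $y_K$ and on the component of the mixture in Proposition \ref{prop:product}. Then $y_1,\dots,y_{K-1}$ are independent and admissible. By Theorem \ref{thm:matrix} and convexity, the limiting law of the spectrum of $\mathsf H$ is within
\[
\eps_K:=\delta_{K-1}+CK^{-1/3}
\]
of $\Sine$. This bound does not depend on $\Lambda$. We let $\Lambda\to\infty$ and apply Proposition \ref{prop:reduce}.
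\end{proof}

\appendix

\section{Proof of Corollary \ref{cor:gaps}}
Let $f$ be continuous with compact support in $(0,\infty)$. For a configuration, let $\pi s$ be the length of the gap containing the origin, and put $\Phi=f(s)/s$. Put $\Phi=0$ if there is no such bounded gap. The function $\Phi$ is bounded, and it is continuous at almost every configuration of the sine process. The gap containing a fixed point has the size-biased spacing law, so the mean of $\Phi$ under $\Sine$ is $\int f\,dF_{\mathrm{GUE}}$. On the other hand, integrating over $E$ one gap at a time gives
\[
\sE\Phi=\Big(\int_X^{2X}\rho\Big)^{-1}\sum_{X\le\lambda_j\le2X}f(s_j)+o(1).
\]
We sum over dyadic ranges and use Weyl's law. By Theorem \ref{thm:main},
\[
\limsup_{N\to\infty}\Big|\frac1N\sum_{j\le N}f(s_j)-\int f\,dF_{\mathrm{GUE}}\Big|
\]
is bounded by a number which depends only on $f$ and $K$ and tends to zero as $K\to\infty$. Since $F_{\mathrm{GUE}}$ is a continuous probability distribution on $(0,\infty)$, finitely many such $f$ control $\mathcal D_N$ to any given accuracy.\qed

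\section{Proof of Theorem \ref{thm:single}}
Almost every sequence $(x_j)$ satisfies Theorem \ref{thm:main} for all $K$. Suppose that $\tau_1,\dots,\tau_{K-1}$ have been chosen, with the corresponding matrix $\Gamma(-1)$ invertible. Choose $X_K\ge X_{K-1}+1$, starting from $X_0=1$, so that
\[
\dist(\mathcal L_X(\cH_K),\Sine)\le2\eps_K\qquad\text{for all }X\ge X_K\text{ and all }\tau_K.
\]
By \eqref{eq:krein} and the Schur complement formula,
\[
(\cH_K+1)^{-1}-(\cH_{K-1}+1)^{-1}=\frac{|\varphi\rangle\langle\varphi|}{\tau_K-b},
\]
where $\varphi\in L^2(\T^3)$ and $b\in\R$ do not depend on $\tau_K$. Take any $\tau_K>b$ so large that this operator has norm at most $2^{-K}X_K^{-3}$.

The resolvents at $-1$ then increase in norm to a compact operator. It dominates $(\cH_0+1)^{-1}$, so it is positive and injective. It therefore equals $(\cH_\infty+1)^{-1}$ for a semibounded self-adjoint operator $\cH_\infty$ with discrete spectrum.

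Let $X_K\le X<X_{K+1}$. The resolvents of $\cH_\infty$ and $\cH_K$ differ in norm by at most $X^{-3}$. So their eigenvalues below $3X$ differ by $O(1/X)$, which is negligible compared with the mean spacing $1/\rho(X)$. Hence
\[
\dist(\mathcal L_X(\cH_\infty),\Sine)\le2\eps_K+o(1)\longrightarrow0.
\]
Since $K\le X$, the same comparison shows that $\cH_\infty$ obeys Weyl's law. The argument of Appendix A now gives $\mathcal D_N(\cH_\infty)\to0$.\qed

\end{document}
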